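\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{fact}{Fact}[section]
\newtheorem{lemma}[fact]{Lemma}
\newtheorem{theorem}[fact]{Theorem}

\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\pE}{\tilde{\mathbb E}}

\title{Finding Small Sparse Cuts without the Square Root Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that an undirected graph on $n$ vertices has a set of volume at most $k$ and conductance at most $\varphi$.
Kwok and Lau, and independently Oveis Gharan and Trevisan, showed how to find a set of volume at most $k^{1+\epsilon}$ and conductance $O(\sqrt{\varphi/\epsilon})$.
We remove the square root.
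\begin{itemize}
\item A set of volume at most $k^{1+\epsilon}$ and conductance $O(\varphi/\epsilon)$ can be found in polynomial time for every fixed $\varphi$, and in quasi-polynomial time for all $\varphi$.
\item For fixed $\epsilon$, a set of volume at most $(1+\epsilon)k$ and conductance $O(\varphi\log^{2/3}k)$ can be found in quasi-polynomial time.
\end{itemize}
We also give a local algorithm, a nonlinear random walk, that finds a set of volume at most $k^{1+\epsilon}$ and conductance $O((\varphi/\epsilon)^{1/2+\sqrt{\epsilon}/6})$ in time $k^{1+\epsilon}\poly(\log k/\varphi)$.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a simple connected undirected graph with $n$ vertices and $m$ edges, and let $d(y)$ be the degree of a vertex $y$.
A nonempty set $S\subseteq V$ has volume $\vol(S)=\sum_{y\in S}d(y)$ and conductance $\phi(S)=|\delta(S)|/\vol(S)$, where $\delta(S)$ is the set of edges leaving $S$.
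For $k\le m$, the small sparsest cut problem asks for a set attaining $\phi_k(G)=\min_{\vol(S)\le k}\phi(S)$.
The case $k=m$ is the sparsest cut problem.
There, Cheeger's inequality~\cite{alon-milman} loses a square root, linear programming loses a factor $O(\log n)$~\cite{leighton-rao}, and semidefinite programming loses a factor $O(\sqrt{\log n})$~\cite{arv}.

For general $k$, the problem is the subject of the small set expansion conjecture~\cite{raghavendra-steurer}, and the known algorithms again lose either a square root or a logarithm.
Suppose that $\phi_k(G)\le\varphi$.
With volume $O(k)$, one can achieve conductance $O(\sqrt{\varphi\log(2m/k)})$~\cite{rst}, or $O(\varphi\sqrt{\log n\log(2m/k)})$~\cite{bansal+}, or $O(\varphi\log k)$~\cite{hasan-chwa}.
Anand, Lee, Li and Saranurak~\cite{anand+} replaced $k$ in the last bound by the number of edges in the optimal cut.
The work closest to ours is that of Kwok and Lau~\cite{kwok-lau} and of Oveis Gharan and Trevisan~\cite{gharan-trevisan}, who used random walks to achieve conductance $O(\sqrt{\varphi/\epsilon})$ with volume $k^{1+\epsilon}$.
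Kwok and Lau deduce conductance $O(\sqrt{\varphi\log k/\epsilon})$ with volume $(1+\epsilon)k$.

Random walks also give local algorithms, which start from one vertex and read only a small part of the graph~\cite{spielman-teng,acl}.
The bound $O(\sqrt{\varphi/\epsilon})$ can be achieved locally~\cite{kwok-lau,gharan-trevisan}.
The local algorithms known to beat the square root need an additional assumption.
The target set must be well connected inside~\cite{zlm,crd}, or the graph must have further expansion properties~\cite{kwok-lau-lee}, or the seeds must already cover a good part of the target set~\cite{fwy}.

\subsection{Main Results}

Our main result is that volume $k^{1+\epsilon}$ suffices for a constant factor approximation of the conductance.
Below, $c_0$ is an absolute constant.

\begin{theorem}\label{thm:main}
Given $G$, $k\le m$ and $\varphi\in[\phi_k(G),1]$, one can do the following.
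\begin{enumerate}
\item For any $c_0/\ln k\le\epsilon\le1$, find a set $S$ with $\phi(S)=O(\varphi/\epsilon)$ and $\vol(S)\le k^{1+\epsilon}$, in deterministic time
\[\min\big\{k^{O(1/\varphi^2)}\poly(n),\ n^{\polylog n}\big\}.\]
\item For any fixed $\epsilon>0$, find a set $S$ with $\phi(S)=O(\varphi\log^{2/3}k)$ and $\vol(S)\le(1+\epsilon)k$, with high probability in time $n^{\polylog n}$.
\end{enumerate}
\end{theorem}

The conductance in Theorem~\ref{thm:main}(1) is the square of that in~\cite{kwok-lau,gharan-trevisan}, at the same volume.
The running time is polynomial when $\varphi$ is a constant, which is the regime of the small set expansion conjecture.
For smaller $\varphi$ we only obtain quasi-polynomial time.
Our second result is a weaker improvement of the exponent $1/2$, but its algorithm is local and takes polynomial time for every $\varphi$.

\begin{theorem}\label{thm:local}
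Let $0<\beta\le1$ and $\nu=\beta^2(1-\beta)^{2(1-\beta)/\beta}\le\beta^2$, where $0^0=1$.
Let $2\le k\le m$ and $1/k\le\epsilon\le1$, and let $U$ be a set with $\vol(U)\le k$ and $\phi(U)\le\varphi\le1$.
Given $\beta,\epsilon,k,\varphi$ and an initial vertex drawn from $U$ in proportion to its degree, a deterministic local algorithm finds a set $S$ with
\[\phi(S)=O\big((\varphi/\epsilon)^{1/(2-\beta)}\big)\quad\text{and}\quad\vol(S)\le k^{1+\nu+\epsilon},\]
with probability at least $\epsilon/(2\nu+2\epsilon)$.
It uses $O(k^{1+\nu+\epsilon}\varphi^{-4}\log^2k)$ operations.
\end{theorem}

Applying this with $\epsilon/2$ in place of $\epsilon$ and with $\beta=\sqrt{\epsilon/2}$ gives volume $k^{1+\epsilon}$ and conductance $O((\varphi/\epsilon)^{1/2+\sqrt\epsilon/6})$, with probability at least $1/4$.
The choice $\beta=1/2$ gives conductance $O((\varphi/\epsilon)^{2/3})$ with volume $k^{17/16+\epsilon}$.
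In Section~\ref{s:remarks} we state what remains open.

\subsection{Techniques}

For Theorem~\ref{thm:main} we solve a sum-of-squares relaxation~\cite{lasserre}, whose solution behaves like a random set $S$ of volume $k$ and conductance $\varphi$.
Let $T$ be the intersection of $j=O(1/\epsilon)$ independent copies of $S$; this is analogous to the tensoring of vector solutions in~\cite{cmm}.
Then $T$ has conductance $O(j\varphi)$.
Moreover, when $T$ contains a vertex $x$, almost all of it lies in an explicit set $N_x$ of volume about $k^{1+\epsilon}$.

We would like to take a level set of the function $y\mapsto\Pr[x,y\in T]$.
The difficulty is that averaging over $x$ favours the outcomes in which $T$ is large, and these may have a large boundary.
We correct the bias by reweighting the solution, in the sense of~\cite{bks}.
The weight comes from a random walk that is reflected at the boundary of $T$, and is killed there only with a small probability $\kappa$.
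We compare an upper and a lower bound on the decay of this walk, as in~\cite{abs,kwok-lau,gharan-trevisan}.
This gives conductance about $\sqrt{\kappa j\varphi}+j\varphi$.
The usual choice $\kappa=1$ gives the square root, and a small $\kappa$ removes it.
To keep the walk short when $\varphi$ is tiny, we run it on clusters of vertices.

For Theorem~\ref{thm:local} we slow down the lazy random walk on edges whose endpoints have very different values.
The exponent $1/(2-\beta)$ is familiar from $p$-norm diffusions~\cite{fwy,liu-gleich}.
Since the walk is not linear, one cannot find a good initial vertex by averaging as in~\cite{kwok-lau}.
We instead follow the walks from all vertices of $U$ together, with a logarithmic potential in the style of Donsker and Varadhan~\cite{donsker-varadhan}.

\section{Finding Small Sparse Cuts}\label{s:main}

We describe the relaxation and the algorithm, then define and analyze the reflected walk, and finally prove Theorem~\ref{thm:main}.
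In this section $U$ is a set with $\vol(U)\le k$ and $\phi(U)\le\varphi$.
We have $\varphi\ge1/k$ by connectivity, and we may assume $k\ge4$.
We fix $0<\epsilon\le1$ and put $j=1+\lceil6/\epsilon\rceil$.

\subsection{The Relaxation}

The unknown set $S$ is described by variables $s_y$ with the relations $s_y^2=s_y$.
Quantities such as $\vol(S)$ and $|\delta(S)|=\sum_{yz\in E}(s_y-s_z)^2$ are then polynomials.
Let $\mathcal P$ be a family of disjoint vertex sets, called \emph{cells}.
Each cell $C$ gets one more variable, its \emph{label}, whose value is the pair $(\vol(S\cap C),|\delta(S\cap C)|)$.
Formally, there are indicators $\ell_{C,a,b}$ for integers $0\le a,b\le\vol(C)$.
The relations say that the indicators of a cell are idempotent, have pairwise products zero, sum to one, and satisfy
\[\ell_{C,a,b}\,(\vol(S\cap C)-a)=\ell_{C,a,b}\,(|\delta(S\cap C)|-b)=0.\]

A \emph{solution of degree $L$} for $\mathcal P$ is a linear functional $\pE$ on the polynomials of degree at most $2L$ with the following properties.
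It vanishes on multiples of the relations, it has $\pE1=1$, it has $\pE q^2\ge0$ whenever $\deg q\le L$, and
\begin{equation}\label{e:sdp}
\pE\vol(S)\ge1,\qquad \pE|\delta(S)|\le\varphi\,\pE\vol(S),\qquad \pE[(k-\vol(S))\,g]\ge0.
\end{equation}
Here $g$ ranges over the indicators of assignments to at most two variables, where a label counts as one variable.
Evaluation at $S=U$ is a solution, and the solutions form a semidefinite program of size $n^{O(L)}$.
As usual we treat such programs as solved exactly.
The coefficients in our analysis are at most exponential in the size of the program, so the error of the ellipsoid method can be made negligible.

We write $P\preceq Q$ if $Q-P$ is a sum of squares modulo the relations.
This implies $\pE P\le\pE Q$ when $L$ is at least the degree of the certificate.
A nonnegative function of $O(1)$ variables is a nonnegative combination of indicators, so it is a sum of squares of degree $O(1)$.
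A product of sums of squares is a sum of squares.

\subsection{Algorithm}

For $p>0$, define the pseudometric $\rho(y,z)=\pE(s_y-s_z)^2/p$.
Let $\rho(A)$ be its sum over the edges inside a set $A$.
Let $c>0$ be a small absolute constant, which is fixed in Lemma~\ref{l:T}.
A \emph{frame} for $\pE$ consists of a nonempty set $W$, a partition $\mathcal P$ of $W$ into cells, and numbers $p,\Delta,\lambda$ such that:
\begin{enumerate}
\item[(F1)] $p\le\pE s_y\le e^{1/j}p$ for all $y\in W$;
\item[(F2)] $|\delta(W)|+j\rho(W)\le50j\varphi\vol(W)$;
\item[(F3)] every cell has $\rho$-diameter at most $\Delta$, and $\sum_C|\delta(C)|\le\lambda\vol(W)$;
\item[(F4)] $j\Delta\le c$ and $j\Delta^2\lambda\le\varphi\le\lambda$.
\end{enumerate}
Singleton cells satisfy (F3) and (F4) with $\Delta=0$ and $\lambda=1$.
The next lemma provides (F1) and (F2) with some slack.

\begin{lemma}\label{l:W}
From the values $\pE s_ys_z$ of a solution, one can compute in polynomial time a number $p\ge1/(8m)$ and a nonempty set $W$ such that $p\le\pE s_y\le e^{1/(2j)}p$ on $W$, $|\delta(W)|+j\rho(W)\le36j\varphi\vol(W)$, and
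\begin{equation}\label{e:hered}
j\rho(A)\le36j\varphi\vol(A)+|\delta(A)|\qquad\text{for all }A\subseteq W.
\end{equation}
\end{lemma}
\begin{proof}
Let $p_y=\pE s_y$ and $v=\pE\vol(S)\ge1$.
Group the vertices with $p_y>0$ by the value of $\lfloor2j\ln p_y+\theta\rfloor$, where $\theta$ is uniform in $[0,1)$.
For a group $B$, let $p_B=\min_{y\in B}p_y$, and define its cost as $p_B|\delta(B)|+j\sum\pE(s_y-s_z)^2$, where the sum is over the edges inside $B$.

An edge $yz$ with $p_y>p_z$ is separated with probability at most
\[\min\{1,2j\ln(p_y/p_z)\}\le4j(p_y-p_z)/p_y,\]
and then it costs at most $2p_y$.
Since $p_y-p_z\le\pE(s_y-s_z)^2$, the expected total cost is at most $9j\varphi v$.
The groups with $p_B<1/(8m)$ contribute at most $1/2$ to $v$, so the other groups have $\sum_Bp_B\vol(B)\ge v/4$.
Hence, for some $\theta$, some group has $p_B\ge1/(8m)$ and cost at most $36j\varphi\,p_B\vol(B)$.
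We find such a set $B$ by trying all intervals of values of $p_y$.

Put $p=p_B$, and let $\omega(y)$ be half the sum of $\rho(y,z)$ over the neighbours $z\in B$ of $y$.
Then $\rho(A)\le\omega(A)$ for $A\subseteq B$, with equality for $A=B$.
By parametric minimum cut, find $W\subseteq B$ minimizing $\xi=(|\delta(W)|+j\omega(W))/\vol(W)$.
Then $\xi\le36j\varphi$.
For $A\subseteq W$, minimality gives
\[\xi\vol(W\setminus A)\le|\delta(W\setminus A)|+j\omega(W\setminus A)\le\xi\vol(W)+|\delta(A)|-j\omega(A),\]
which implies (\ref{e:hered}).
\end{proof}

Given a frame, let $r_C$ be the indicator of $\vol(S\cap C)\ge\vol(C)/2$, which is a function of the label of $C$.
For $y\in C$ put $\hat s_y=\max\{s_y,r_C\}$.
For $x\in W$ define
\[N_x=\{y\in W:\pE[\hat s_x\hat s_y]\ge pk^{-\epsilon}\}.\]
The algorithm first computes a solution together with a frame, as explained in Section~\ref{s:proof}.
For each $x\in W$ it then finds the subset of $N_x$ of least conductance, which takes polynomial time by maximum flow~\cite{lang-rao}.
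It outputs the best of these sets.

\begin{theorem}\label{t:round}
Let $\pE$ be a solution of degree $L$ for $\mathcal P$, and let $(W,\mathcal P,p,\Delta,\lambda)$ be a frame for it.
Suppose that $L$ is at least a large constant times $(\lambda/\varphi)^2\ln k$.
Then every $N_x$ has volume at most $6k^{1+\epsilon}$, and some $N_x$ contains a set of conductance $O(j\varphi)$.
\end{theorem}

The proof takes the next three subsections.
We set
\[h=j\varphi/c,\qquad\Lambda=j\lambda/c,\qquad\kappa=h/\Lambda=\varphi/\lambda\le1,\]
and we let $\tau$ be the power of two with $200\ln k\le\tau\kappa^2<400\ln k$.

\subsection{Intersecting Independent Copies}

We begin with two estimates for a single copy.
For $y\in C$ we have
\[\tfrac12\vol(C)\,(s_y-r_C)^2\preceq\sum_{z\in C}d(z)(s_y-s_z)^2.\]
Indeed, the right side equals $s_y\vol(C\setminus S)+(1-s_y)\vol(C\cap S)$, so this is an inequality between functions of $s_y$ and one label.
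By (F1), (F3) and (F4),
\begin{equation}\label{e:dev}
\pE(s_y-r_C)^2\le2\Delta p,\qquad(1-2\Delta)p\le\pE r_C\le\pE\hat s_y\le e^{2/j}p.
\end{equation}
Also $\vol(C)r_C\preceq2\vol(S\cap C)$, and so $\sum_{y\in W}d(y)\hat s_y\preceq3\vol(S)$.
By (\ref{e:sdp}), every nonnegative function $g$ of at most two variables satisfies
\begin{equation}\label{e:spread}
\sum_{y\in W}d(y)\,\pE[\hat s_yg]\le3k\,\pE g.
\end{equation}
For $g=\hat s_x$ the right side is at most $6kp$.
This proves $\vol(N_x)\le6k^{1+\epsilon}$.
Since $x\in N_x$ and a single vertex has conductance one, we may assume $h\le1$ from now on.

Take $j$ copies $S_1,\dots,S_j$ of all the variables, written $s^i_y$, $r^i_C$ and so on.
Extend $\pE$ to them multiplicatively.
A tensor product of positive semidefinite matrices is positive semidefinite, so $\pE q^2\ge0$ whenever $q$ has degree at most $L$ in each copy.
All certificates below have degree $O(\tau)$ in each copy, and so they are respected by $\pE$.

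Define $T\subseteq W$ cell by cell:
\[T\cap C=\begin{cases}
S_1\cap\dots\cap S_j\cap C&\text{if $r_C^i=1$ for all $i$,}\\
S_i\cap C&\text{if $i$ is the only index with $r_C^i=0$,}\\
\emptyset&\text{otherwise.}
\end{cases}\]
For singleton cells, $T$ is just $W\cap S_1\cap\dots\cap S_j$.
The indicator $\chi_y$ of $y\in T$ depends on two variables in each copy, and $\chi_y\preceq\prod_i\hat s_y^i$.

A walk on $T$ would have to divide by $\vol(T\cap C)$, which is not possible in low degree.
We use a substitute that depends only on the labels of $C$.
With $r_C^{-i}=\prod_{i'\ne i}r_C^{i'}$, put
\[\mu(C)=\vol(C)\Big(cp^j+\prod_ir_C^i\Big)+\sum_ir_C^{-i}\Big((1-r_C^i)\vol(S_i\cap C)+\frac{|\delta(S_i\cap C)|}{\Lambda}\Big).\]
This is a positive function of one label in each copy, and hence so is $1/\mu(C)$.
Define the excess and the loss of a cell by
\[\operatorname{ex}(C)=\mu(C)-\vol(T\cap C),\qquad \operatorname{loss}(C)=|E(T\cap C,V\setminus T)|+h\operatorname{ex}(C).\]
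Finally let $Y_0=\pE\sum_C\mu(C)$.

\begin{lemma}\label{l:T}
For every cell, $\operatorname{ex}(C)\succeq0$ and $|\delta(T\cap C)|\preceq\Lambda\mu(C)$.
If $c$ is small enough, then $Y_0\ge p^j\vol(W)/2$ and $\pE\sum_C\operatorname{loss}(C)\le hY_0/100$.
\end{lemma}
\begin{proof}
The constants hidden in this proof do not depend on $c$.
By the definition of $T$,
\begin{equation}\label{e:ex}
\operatorname{ex}(C)=cp^j\vol(C)+\Big(\prod_ir_C^i\Big)\sum_{y\in C}d(y)\Big(1-\prod_is_y^i\Big)+\frac1\Lambda\sum_ir_C^{-i}|\delta(S_i\cap C)|,
\end{equation}
which is a sum of squares.
If an edge is in $\delta(T\cap C)$, then it is in $\delta(S_i\cap C)$ for some $i$ with $r_C^{-i}=1$.
Summing this statement over the edges gives $|\delta(T\cap C)|\preceq\Lambda\mu(C)$.
By (\ref{e:dev}), $Y_0\ge(1-2\Delta)^jp^j\vol(W)\ge p^j\vol(W)/2$.

We next bound the excess.
In the middle term of (\ref{e:ex}), the coefficient of $d(y)$ is at most $\sum_ir_C^{-i}(s_y^i-r_C^i)^2$.
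By (\ref{e:dev}), its value under $\pE$ is $O(j\Delta p^j)=O(cp^j)$.
For the last term, (F1)--(F4) give
\[\pE\sum_C|\delta(S\cap C)|\le e^{1/j}p\sum_C|\delta(C)|+p\rho(W)=O(\lambda p\vol(W)).\]
As $j\lambda/\Lambda=c$, we get $\pE\sum_C\operatorname{ex}(C)=O(cp^j\vol(W))$.

It remains to bound $\pE(\chi_y-\chi_z)^2$ for each edge $yz$.
If the edge leaves $W$, this is $O(p^j)$.
If it lies inside a cell $C$, then $(\chi_y-\chi_z)^2\preceq\sum_ir_C^{-i}(s_y^i-s_z^i)^2$, which gives $O(jp^j\rho(y,z))$.

Suppose that the edge joins two cells.
A union bound over the copies gives $\pE(\prod_is_y^i-\prod_is_z^i)^2=O(jp^j\rho(y,z))$.
Let $C$ be the cell of $y$.
The three cases in the definition of $T$ show that $\chi_y\ne\prod_is_y^i$ is possible only if $\hat s_y^i=1$ for all $i$ and $s_y^i\ne r_C^i$ for at least two indices $i$.
By (\ref{e:dev}), this event has value $O(j^2\Delta^2p^j)$, and the same holds at $z$.
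Altogether,
\[\pE|\delta(T)|=O(p^j)\big(|\delta(W)|+j\rho(W)+j^2\Delta^2\lambda\vol(W)\big)=O(j\varphi p^j\vol(W)).\]
Since $j\varphi=ch$, the total loss is $O(chY_0)$, and we choose $c$ accordingly.
\end{proof}

\subsection{Upper Bound and Lower Bound}

We now define a walk on the cells.
For a function $\psi$ on the cells and $y\in C$, we write $\psi(y)=\psi(C)$.
A cell $C$ has one \emph{move} for each edge $yz$ with $y\in C$ and $z\in W\setminus C$.
This move has weight $\chi_y\chi_z$, and its target is the cell of $z$.
There is one more move, of weight $\kappa\operatorname{loss}(C)$, whose target is a dead state at which every function is zero.
By Lemma~\ref{l:T}, the weights $w_l$ of the moves from $C$ satisfy
\begin{equation}\label{e:rate}
w_l\succeq0,\qquad\sum_lw_l\preceq|\delta(T\cap C)|+h\mu(C)\preceq2\Lambda\mu(C).
\end{equation}
Let $D_l$ be $\psi(C)$ minus the value of $\psi$ at the target of move $l$, and define
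\[(R\psi)(C)=\psi(C)-\frac1{4\Lambda\mu(C)}\sum_lw_lD_l.\]
Let $\langle\psi,\psi'\rangle=\sum_C\mu(C)\psi(C)\psi'(C)$.
Then $R$ is self-adjoint, and $\langle\psi,\psi-R\psi\rangle=\mathcal E(\psi)/(4\Lambda)$, where
\[\mathcal E(\psi)=\sum_{yz\in E:\ y,z\in W}\chi_y\chi_z(\psi(y)-\psi(z))^2+\kappa\sum_C\operatorname{loss}(C)\psi(C)^2.\]

Let $\psi_t=R^t\mathbf1$, the probability of surviving $t$ steps.
Its entries are polynomials of degree $O(t)$ in each copy.
By (\ref{e:rate}), $\psi_{t+1}(C)$ has the form $\sum_l\pi_lu_l$, where $\pi_l\succeq0$, $\sum_l\pi_l=1$, and each $u_l$ is zero or an entry of $\psi_t$.
The identity
\[1-\Big(\sum_l\pi_lu_l\Big)^2=\sum_l\pi_l(1-u_l^2)+\sum_{l<l'}\pi_l\pi_{l'}(u_l-u_{l'})^2\]
shows by induction that $\psi_t(C)^2\preceq1$.
We will bound from both sides the quantity
\[X_t=\pE\big[(1+|T|)\,\|\psi_t\|^2\big],\qquad\text{where }|T|=\sum_{x\in W}\chi_x.\]

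\begin{lemma}\label{l:ub}
We have $X_0\le k^2Y_0$.
For $t<\tau$, we have $X_{t+1}\le X_t-\pE[(1+|T|)\mathcal E(\psi_t)]/(4\Lambda)$.
\end{lemma}
\begin{proof}
We have $|T|\preceq\sum_{x\in W}\hat s_x^1$, and $\mu(C)$ is a nonnegative combination of products of label indicators, one from each copy.
So (\ref{e:spread}), applied in the first copy, gives $X_0\le(1+3k)Y_0\le k^2Y_0$.

For each cell,
\[\Big(\sum_lw_l\Big)\Big(\sum_lw_lD_l^2\Big)-\Big(\sum_lw_lD_l\Big)^2=\sum_{l<l'}w_lw_{l'}(D_l-D_{l'})^2\succeq0.\]
Together with (\ref{e:rate}), this gives
\[\|\psi-R\psi\|^2\preceq\frac1{8\Lambda}\sum_C\sum_lw_lD_l^2\preceq\frac{\mathcal E(\psi)}{4\Lambda}.\]
Hence $\|R\psi\|^2=\|\psi\|^2-\mathcal E(\psi)/(2\Lambda)+\|\psi-R\psi\|^2\preceq\|\psi\|^2-\mathcal E(\psi)/(4\Lambda)$.
Now take $\psi=\psi_t$, multiply by $1+|T|$, and apply $\pE$.
\end{proof}

\begin{lemma}\label{l:lb}
We have $X_\tau\ge e^{-\tau\kappa^2/100}\,Y_0$.
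\end{lemma}
\begin{proof}
Let $Y_t=\pE\langle\mathbf1,\psi_t\rangle$.
By self-adjointness, $Y_{2t}=\pE\|\psi_t\|^2\le X_t$.
Since $\pE\|\psi_t-a\mathbf1\|^2\ge0$ for every real $a$, we have $Y_t^2\le Y_0Y_{2t}$.
As $\tau$ is a power of two, it follows that $Y_{2\tau}/Y_0\ge(Y_1/Y_0)^{2\tau}$.
By Lemma~\ref{l:T},
\[Y_1=Y_0-\frac{\kappa}{4\Lambda}\,\pE\sum_C\operatorname{loss}(C)\ge\Big(1-\frac{\kappa^2}{400}\Big)Y_0\ge e^{-\kappa^2/200}\,Y_0.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:round}}

By the two lemmas and the choice of $\tau$, the sequence $X_t$ is nonincreasing, $X_\tau\ge k^{-4}Y_0$, and $X_\tau\ge e^{-\tau\kappa^2/50}X_0$.
So some $t<\tau$ has $X_{t+1}\ge(1-\kappa^2/50)X_t$.
Fix this $t$, and write $X=X_t$ and $\psi=\psi_t$.
Lemma~\ref{l:ub} gives
\begin{equation}\label{e:energy}
\pE[(1+|T|)\mathcal E(\psi)]\le\kappa hX/10.
\end{equation}
For $x\in W$, define $f_x(y)=\pE[\chi_x\chi_y\psi(y)^2]\ge0$ on $W$, and $f_x=0$ outside $W$.

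We first bound the total mass of these functions.
We have
\[\|\psi\|^2=\sum_{y\in W}d(y)\chi_y\psi(y)^2+\sum_C\operatorname{ex}(C)\psi(C)^2.\]
By (\ref{e:energy}), the second sum contributes at most $X/10$ to $X$.
Since $(1+|T|)\chi_y\preceq2|T|\chi_y$, we obtain
\begin{equation}\label{e:mass}
\sum_x\sum_yd(y)f_x(y)\ge0.45X.
\end{equation}

Next we bound their variation.
Extend $\chi$ and $\psi$ by zero outside $W$.
For an edge $yz$,
\begin{align*}
\chi_y\psi(y)^2-\chi_z\psi(z)^2={}&\chi_y(1-\chi_z)\psi(y)^2-\chi_z(1-\chi_y)\psi(z)^2\\
&+\chi_y\chi_z(\psi(y)^2-\psi(z)^2).
\end{align*}
Multiply by $\chi_x$, apply $\pE$, take absolute values, and sum over $x$ and over the edges.
The first two terms on the right are counted in the loss, so they contribute at most $hX/10$ by (\ref{e:energy}).
The third term vanishes unless the edge joins two cells.
In that case we use
\[\pm(\psi(y)^2-\psi(z)^2)\preceq\frac{(\psi(y)-\psi(z))^2}{2\kappa}+\kappa(\psi(y)^2+\psi(z)^2).\]
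The first part contributes at most $hX/20$ by (\ref{e:energy}).
The second part contributes at most $hX$, because $\kappa\sum_C|\delta(T\cap C)|\psi(C)^2\preceq h\|\psi\|^2$.
Therefore
\begin{equation}\label{e:var}
\sum_x\sum_{yz\in E}|f_x(y)-f_x(z)|\le1.15hX.
\end{equation}

Finally we restrict $f_x$ to $N_x$.
Since $\psi(y)^2\preceq1$, we have $f_x(y)\le\pE[\chi_x\chi_y]\le(\pE[\hat s_x\hat s_y])^j$.
By (\ref{e:spread}), the definition of $N_x$, and $\epsilon(j-1)\ge6$,
\[\sum_x\sum_{y\notin N_x}d(y)f_x(y)\le|W|\cdot6kp\,(pk^{-\epsilon})^{j-1}\le12k^{-5}Y_0\le\frac{12X}{k}\le\frac{hX}{20}.\]
The last step uses $h\ge1/(ck)$ and that $c$ is small.
Setting these entries to zero changes each of (\ref{e:mass}) and (\ref{e:var}) by at most $hX/20\le X/20$.
So for some $x$ we get a nonzero function $f\ge0$, supported on $N_x$, with
\[\sum_{yz\in E}|f(y)-f(z)|\le3h\sum_yd(y)f(y).\]
The two sums are the integrals over $a\ge0$ of $|\delta(\{f>a\})|$ and of $\vol(\{f>a\})$.
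Hence some level set of $f$ has conductance at most $3h=O(j\varphi)$.
\qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{s:proof}

For part (1) it is enough to achieve volume $O(k^{1+\epsilon})$.
We can then run the algorithm with $\epsilon/2$, and $k^{\epsilon/2}\ge e^{c_0/2}$ absorbs the constant.

\paragraph{Time $k^{O(1/\varphi^2)}\poly(n)$.}
Suppose first that $G$ has bounded degree.
We use Lemma~\ref{l:W} and singleton cells, so that $\kappa=\varphi$ and $\tau=O(\varphi^{-2}\ln k)$.
The label of a singleton is a function of $s_y$, so no label variables are needed, and the relaxation does not depend on the frame.

In this case the proof uses only a small part of the relaxation.
A step of the walk reads a vertex and its neighbours.
So each monomial of $\psi_t(y)$ is supported within a connected set of $O(t+1)$ vertices that contains $y$.
The same holds for the polynomials that are squared in the certificate of $\psi_t(y)^2\preceq1$.
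Every square used above is built from such polynomials at one vertex and its neighbours, and from the variables of at most one other vertex $x$.

Accordingly, let $\mathcal V$ be the span of the monomials supported within the union of one vertex and a connected set of $O(\tau)$ vertices.
It suffices to define $\pE$ on products of two elements of $\mathcal V$, and to require $\pE1=1$, (\ref{e:sdp}), and $\pE q^2\ge0$ for $q\in\mathcal V$.
The extension to $j$ copies is then positive semidefinite on $\mathcal V^{\otimes j}$.
A graph of bounded degree has $n2^{O(\tau)}$ connected sets of size $O(\tau)$, so this program has size $k^{O(1/\varphi^2)}\poly(n)$.

For general $G$ we use the standard degree reduction.
Replace each vertex $y$ by a cloud of $d(y)$ vertices, one for each incident edge, and join the cloud by a bounded degree graph of edge expansion at least one.
The clouds of $U$ form a set of volume $O(k)$ and conductance at most $\varphi$.
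So we find a set $A'$ with $|A'|=O(k^{1+\epsilon})$ and $|\delta(A')|=O(\varphi/\epsilon)|A'|$.
We may assume $|\delta(A')|\le|A'|/2$, since otherwise $\varphi/\epsilon=\Omega(1)$ and a vertex of minimum degree is a valid output.
Move each cloud to the side that holds its majority.
The number of vertices moved is at most the number of cloud edges in $\delta(A')$.
So the cut does not grow, and the resulting subset of $V$ has volume between $|A'|/2$ and $2|A'|$.

\paragraph{Time $n^{\polylog n}$.}
We use region growing~\cite{leighton-rao,gvy}: given a pseudometric $\rho$ and $\Delta>0$, one can partition $W$ in polynomial time into cells of diameter at most $\Delta/2$ while cutting $O(\rho(W)\ln n/\Delta)$ edges.
Apply this to the output of Lemma~\ref{l:W}, with $\Delta=c'/(j\ln n)$.
If $c'$ is a small enough constant, then (F3) and (F4) hold with $\lambda=\Theta(\varphi\ln n/\Delta)$.
So degree $L=O(j^2\ln^5n)=O(\ln^7n)$ suffices for Theorem~\ref{t:round}.

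The cells now depend on the solution, while the solution must have labels for the cells.
We resolve this by iteration.
Start with any solution without cells, and let $M_0=(\pE s_ys_z)_{y,z}$ be its moment matrix.
Given $M_i$, compute $W$, $p$ and the cells $\mathcal P_i$ from it as above.
Then compute a solution of degree $L$ for $\mathcal P_i$ whose moment matrix $M_{i+1}$ is closest to $M_i$ in Frobenius norm.
This is a projection onto a convex set that contains the moment matrix $M_U$ of $U$, and so
\[\|M_{i+1}-M_U\|^2\le\|M_i-M_U\|^2-\|M_{i+1}-M_i\|^2.\]
We have $\|M_0-M_U\|^2\le n^2$.
Hence, for any constant $a$, some round $i\le n^{2a+2}$ has $\|M_{i+1}-M_i\|\le n^{-a}$.

The numbers $p$, $\varphi$, $\Delta$ and $1/j$ are at least $1/\poly(n)$, and we left slack in (F1)--(F3).
So if $a$ is large enough, the frame computed from $M_i$, with $p$ replaced by $e^{-1/(4j)}p$, is a frame for the new solution.
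Theorem~\ref{t:round} now completes the proof of part (1).

\paragraph{Volume $(1+\epsilon)k$.}
We use the orthogonal separators of Chlamtac, Makarychev and Makarychev~\cite{cmm}, and we round them as Bansal et al.~\cite{bansal+} do.

\begin{lemma}[\cite{cmm}, see also~\cite{bansal+}]\label{l:os}
Fix $0<b<1$ and let $Q\ge2$.
Suppose that the squared distances among the vectors $v_y$, $y\in A$, and the origin satisfy the triangle inequality.
There are $\alpha\ge1/\poly(|A|,Q)$ and $D=O_b(\sqrt{\log|A|\log Q})$ such that one can sample in polynomial time a set $Z\subseteq A$ with:
\begin{enumerate}
\item $\Pr[y\in Z]=\alpha\|v_y\|^2$;
\item $\Pr[y,z\in Z]\le\Pr[y\in Z]/Q$ whenever $\|v_y-v_z\|^2\ge b\|v_y\|^2$;
\item $\Pr[Z\text{ separates $y$ and $z$}]\le\alpha D\|v_y-v_z\|^2$.
\end{enumerate}
\end{lemma}

Run the quasi-polynomial algorithm with $\epsilon'=(\ln k)^{-2/3}$ in place of $\epsilon$, so that $j=O(\ln^{2/3}k)$.
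It finds $A\subseteq W$ with $\vol(A)\le6k^{1+\epsilon'}$ and $\phi(A)=O(j\varphi)$.
Let $\pE$ be the solution from which this $W$ was computed, with $p$ and $\rho$ as in Lemma~\ref{l:W}.
By (\ref{e:hered}), $\rho(A)=O(\varphi\vol(A))$.
We may assume $\epsilon\le1$.
Apply Lemma~\ref{l:os} to vectors with $\langle v_y,v_z\rangle=\pE s_ys_z$, with $b=\epsilon/3$ and $Q=12k^{\epsilon'}/b$.
Then $D=O(\sqrt{\epsilon'}\ln k)=O(\ln^{2/3}k)$, and
\[\mathbb E|\delta(Z)|\le\alpha p\,(2|\delta(A)|+D\rho(A))=O(\varphi\ln^{2/3}k)\,\alpha p\vol(A).\]

Condition on $y\in Z$.
A vertex $z$ with $\|v_y-v_z\|^2<b\|v_y\|^2$ has $\pE s_ys_z\ge(1-b)\pE s_y$.
By (\ref{e:sdp}), such vertices have total volume at most $k/(1-b)$.
The rest of $Z$ has expected volume at most $\vol(A)/Q\le bk/2$.
So with conditional probability at least $1/2$ the set $Z$ is \emph{small}, meaning that $\vol(Z)\le k/(1-b)+bk\le(1+\epsilon)k$.

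It follows that $\mathbb E[\vol(Z)\mathbf1_{\rm small}]\ge\alpha p\vol(A)/2$.
For a suitable $h'=O(\varphi\ln^{2/3}k)$, the random variable $\vol(Z)\mathbf1_{\rm small}-|\delta(Z)|/h'$ therefore has mean at least $\alpha p\vol(A)/4$.
It never exceeds $\vol(A)$, so it is positive with probability at least $\alpha p/4\ge1/\poly(n)$.
When it is positive, $Z$ is nonempty and small and has $\phi(Z)\le h'$.
Repeated sampling proves part (2).
\qed

\section{Local Graph Partitioning}\label{s:local}

This section is independent of Section~\ref{s:main} and has its own notation.
With the parameters of Theorem~\ref{thm:local}, put $\alpha=1-\beta$, $p=1/(1+\nu)$, and
\[K=k^{1+\nu+\epsilon},\quad h=\Big(\frac{1040\varphi}{\epsilon}\Big)^{1/(2-\beta)},\quad\eta=h^\beta,\quad\theta=\frac\epsilon{12},\quad\tau=\Big\lceil\frac{128\ln k}{h^2}\Big\rceil.\]
If $h\ge1$ we output the initial vertex, so assume $h<1$.

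The walk is built from an \emph{exchange} between two positive values $a=\mu(1+s)$ and $b=\mu(1-s)$.
Keep $\mu$ fixed, and let $s$ follow $\dot s=-\sigma(s)$ for time $\eta$, where $\sigma(s)=\sgn(s)|s|^\alpha$.
Explicitly, $s$ becomes $s'=\sgn(s)(|s|^\beta-\beta\eta)_+^{1/\beta}$.
The new values are $F(a,b)=\mu(1+s')$ and $F(b,a)=\mu(1-s')$.

From the initial vertex $x$, set $g_0(x)=\theta+K/d(x)$, and $g_0=\theta$ elsewhere.
One step computes
\[\bar g_t(y)=\frac1{d(y)}\sum_{z:\,yz\in E}F(g_t(y),g_t(z)).\]
We truncate in the manner of~\cite{spielman-teng}: set $g_{t+1}(y)=\bar g_t(y)$ if this is at least $\theta e^{\eta\varphi}$, and $g_{t+1}(y)=\theta$ otherwise.
An exchange preserves the sum of the two values and keeps both between $a$ and $b$.
So for all $t$,
\begin{equation}\label{e:trunc}
g_t\ge\theta,\qquad\sum_yd(y)(g_t(y)-\theta)\le K,\qquad e^{-\eta\varphi}\bar g_t\le g_{t+1}\le\bar g_t.
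\end{equation}
The \emph{level sets} are the nonempty sets $\{g_t>a\}$ with $t\le\tau$ and $a\ge1+\theta$.
They have volume at most $K$ by (\ref{e:trunc}).
The algorithm outputs the level set of least conductance.

\subsection{Upper Bound}

\begin{lemma}\label{l:lub}
If every level set has conductance at least $h$, then $g_\tau\le1+2\theta$ everywhere.
\end{lemma}
\begin{proof}
Let $H(a)=(a-1-\theta)_+^2$ and $\Gamma_t=\sum_yd(y)H(g_t(y))$.
Since $H$ is convex and nondecreasing, $\Gamma_t-\Gamma_{t+1}$ is at least the sum over the edges of the amount by which the exchange decreases $H(a)+H(b)$.

Consider an edge with values $a\ge b$.
Either $s'\le s/2$, or $s$ moves at speed at least $(s/2)^\alpha$ for time $h^\beta$.
In both cases $s-s'\ge\min\{h,s/2\}$.
Let $u=\sqrt{H(a)}$ and $v=\sqrt{H(b)}$.
The amount $\mu(s-s')$ that is moved from $a$ to $b$ is at most $(a-b)/2$, and it is at least
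\[J=\tfrac14\min\{2h(u+v),\,u-v\}.\]
By convexity, the decrease of $H(a)+H(b)$ is at least
\[u^2+v^2-(u-J)^2-(v+J)^2\ge J(u-v)\ge\tfrac14\Big(h(u^2-v^2)-\tfrac14h^2(u+v)^2\Big).\]

Integrating over the level sets shows that $u^2-v^2$ sums over the edges to at least $h\Gamma_t$.
Also $(u+v)^2$ sums to at most $2\Gamma_t$.
Hence $\Gamma_{t+1}\le(1-h^2/8)\Gamma_t$.
Since $\Gamma_0\le K^2\le k^6$, we get $\Gamma_\tau\le k^{-10}\le\theta^2$, which proves the lemma.
\end{proof}

\subsection{Lower Bound}

Fix positive weights $\omega_x$ for $x\in U$.
For a positive vector $a=(a_x)_{x\in U}$, define
\[\Phi(a)=\frac1p\ln\sum_{x\in U}\omega_xa_x^p.\]
This function is increasing and concave, and $\Phi(ta)=\Phi(a)+\ln t$ for $t>0$.
The next lemma is where the value of $\nu$ comes from.

\begin{lemma}\label{l:edge}
If the exchange is applied to each coordinate of two positive vectors $a$ and $b$, then $\Phi(a)+\Phi(b)$ does not decrease.
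\end{lemma}
\begin{proof}
The coordinates are continuous and piecewise smooth functions of time, so it suffices to show that the derivative is nonnegative.
Write $a_x=\mu_x(1+s_x)$ and $b_x=\mu_x(1-s_x)$.
Put $A=\sum_x\omega_xa_x^p$ and $B=\sum_x\omega_xb_x^p$, and
\[P_x=\frac{\omega_x\mu_xb_x^{p-1}}B,\qquad Q_x=\frac{\omega_x\mu_xa_x^{p-1}}A,\qquad z_x=\frac{P_x-Q_x}{P_x+Q_x}.\]
The derivative of $\Phi(a)+\Phi(b)$ is $\sum_x(P_x+Q_x)\sigma(s_x)z_x$.
Since $\sum_xP_x(1-s_x)=1=\sum_xQ_x(1+s_x)$, we have
\begin{equation}\label{e:balance}
\sum_x(P_x+Q_x)(s_x-z_x)=0.
\end{equation}
By symmetry assume $A\ge B$, and define $r\in[0,1)$ by $p\artanh r=\frac12\ln(A/B)$.
Then
\[\artanh z_x=\tfrac12\ln(P_x/Q_x)=p\artanh r+(1-p)\artanh s_x.\]
In particular, $z_x$ lies between $r$ and $s_x$.

Let $\gamma=\alpha^\alpha\beta^\beta$, so that $\nu^\beta=\gamma^2$.
The weighted AM--GM inequality gives $u^\alpha v^\beta\le\gamma(u+v)$ for $u,v\ge0$.
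By (\ref{e:balance}), it is enough to prove that each pair $(s,z)=(s_x,z_x)$ satisfies
\[\sigma(s)z\ge\gamma r^\alpha(s-z).\]
If $s=0$, this holds because $z\ge0$.

If $s=-u<0$, the claim is $u^\alpha z\le\gamma r^\alpha(u+z)$.
This is clear for $-u\le z\le0$.
For $0<z\le r$, it follows from $u^\alpha z\le r^\alpha u^\alpha z^\beta$.

If $s>0$, the concavity of $\tanh$ on $[0,\infty)$ gives $z\ge pr+(1-p)s=p(r+\nu s)$.
In particular $s-z\le ps$, and so
\[s^\alpha z\ge p\,s^\alpha\,r^\alpha(\nu s)^\beta/\gamma=\gamma r^\alpha ps\ge\gamma r^\alpha(s-z).\qedhere\]
\end{proof}

Let $g_t^x$ be the walk from $x$, let $\mathbf g_t(y)=(g_t^x(y))_{x\in U}$, and define
\[\Psi_t=\frac1{\vol(U)}\sum_{y\in U}d(y)\,\Phi(\mathbf g_t(y)).\]

\begin{lemma}\label{l:llb}
For all $t$, we have $\Psi_{t+1}\ge\Psi_t-2\eta\varphi$.
\end{lemma}
\begin{proof}
Apply $F$ to vectors coordinatewise.
By (\ref{e:trunc}) and concavity,
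\[d(y)\,\Phi(\mathbf g_{t+1}(y))\ge\sum_{z:\,yz\in E}\Phi\big(F(\mathbf g_t(y),\mathbf g_t(z))\big)-\eta\varphi\,d(y).\]
Sum this over $y\in U$.
By Lemma~\ref{l:edge}, the two terms of an edge $yz$ inside $U$ add up to at least $\Phi(\mathbf g_t(y))+\Phi(\mathbf g_t(z))$.
During an exchange we have $\dot a=-\mu\sigma(s)\ge-a$, and so $F(a,b)\ge e^{-\eta}a$.
Hence the term of an edge that leaves $U$ at $y$ is at least $\Phi(\mathbf g_t(y))-\eta$.
There are at most $\varphi\vol(U)$ such edges.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

Call $x\in U$ \emph{bad} if every level set of its walk has conductance at least $h$, and \emph{good} otherwise.
Let $v=\vol(U)$, and let $\xi v$ be the volume of the bad vertices.
Choose $\omega_x=d(x)$ for bad $x$, and $\omega_x=d(x)(v/K)^p$ for good $x$.

At time zero, the term $x=y$ shows that $\Phi(\mathbf g_0(y))$ is at least $\ln K$ for bad $y$, and at least $\ln v$ for good $y$.
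So $\Psi_0\ge\ln v+\xi\ln(K/v)$.

At time $\tau$, consider the degree-weighted average of $g_\tau^x$ over $U$.
For bad $x$ it is at most $1+2\theta$ by Lemma~\ref{l:lub}.
For good $x$ it is at most $(1+2\theta)K/v$ by (\ref{e:trunc}).
By the concavity of $\Phi$,
\[\Psi_\tau\le\frac1p\ln\big((1+2\theta)^pv\big)\le(1+\nu)\ln v+2\theta.\]

We have $2\theta\le\frac\epsilon4\ln k$ and $2\tau\eta\varphi\le260\varphi h^{\beta-2}\ln k=\frac\epsilon4\ln k$.
So Lemma~\ref{l:llb} gives
\[\xi(\nu+\epsilon)\ln k\le\xi\ln(K/v)\le\nu\ln v+2\theta+2\tau\eta\varphi\le(\nu+\epsilon/2)\ln k.\]
Thus $1-\xi\ge\epsilon/(2\nu+2\epsilon)$, as claimed.

It remains to bound the work.
We store only the values above $\theta$, and a step reads only the edges incident to the stored vertices.
By (\ref{e:trunc}) and the truncation rule, these vertices have volume at most $K/(\theta\eta\varphi)=O(K/(\epsilon h)^2)$.
There are $\tau$ steps, and sorting and searching cost a factor $O(\log k)$.
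The total is $O(K\epsilon^{-2}h^{-4}\log^2k)$ operations, which is $O(K\varphi^{-4}\log^2k)$ because $h\ge\varphi/\epsilon$.
Here taking a power counts as one operation.
Rounding the values down to $O(\log k)$ bits has the same effect on the analysis as truncation, and changes only the constants.
\qed

\section{Concluding Remarks}\label{s:remarks}

We have shown that a volume slack of $k^\epsilon$ allows the conductance to be approximated within a factor $O(1/\epsilon)$.
One should not expect such a guarantee in polynomial time with volume $O(k)$, even for constant $\varphi$.
As Kwok and Lau~\cite{kwok-lau} observe, that would refute the small set expansion conjecture.

The natural strengthening of Theorem~\ref{thm:main}(1) is a running time that is polynomial for all $\varphi$, and we have not proved it.
Our relaxation must be able to follow the reflected walk for all of its steps, and this determines its size.
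In time polynomial in both $n$ and $1/\varphi$, the best we can prove is Theorem~\ref{thm:local}.

The exponent $2/3$ in Theorem~\ref{thm:main}(2) comes from balancing the factor $1/\epsilon'$ against the distortion $\sqrt{\epsilon'}\log k$ of orthogonal separators.
We do not know whether it can be lowered to $1/2$, which would match the bound of~\cite{arv} for the sparsest cut problem.

\end{document}
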